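# Splines, the exotic Fourier transform, and Hochschild homology of Soergel bimodules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach a module of splines with a dot action to every Soergel bimodule of a finite Coxeter group. Its character gives a uniform definition of the truncated exotic Fourier transform of Lusztig and Malle, and case-free proofs of the basic properties of that transform. We also prove that the Hochschild homology of Soergel bimodules is free and computes Gomi's Markov trace for every finite Coxeter group, settling the remaining types $H_3$ and $H_4$.

## 1. Introduction

Let $(W,S)$ be a finite Coxeter system of rank $n$ with complexified reflection representation $V$. Put $R=\operatorname{Sym}V$, with $V$ in degree 2, and $Q=\operatorname{Frac}R$. A reflection $r$ has root $\alpha_r$. Graded dimensions are series in $v$, and $q=v^2$.

Let $H$ be the Hecke algebra over $\mathbb C[v^{\pm1}]$, with $(T_s-q)(T_s+1)=0$, Kazhdan–Lusztig basis $b_w=C'_w$, and trace $\tau(T_w)=\delta_{w,e}$. Each $\varphi\in\operatorname{Irr}W$ deforms to a character $\varphi_v$ of $H$. The fake degree $\operatorname{Feg}_\varphi(q)$ is the graded multiplicity of $\varphi$ in the coinvariant algebra. The generic degrees are defined by
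$$\tau=W(q)^{-1}\sum_\varphi\operatorname{Deg}_\varphi(q)\,\varphi_v,\qquad W(q)=\sum_wq^{\ell(w)}.$$
The two-sided cells partition $\operatorname{Irr}W$ into *families*.

### 1.1 The problems and previous results

The *truncated exotic Fourier transform* is a pairing $\{\,,\}$ on $\operatorname{Irr}W$ with three basic properties:

- **(F1)** $\{\varphi,\psi\}=\{\psi,\varphi\}$.
- **(F2)** $\{\varphi,\psi\}=0$ unless $\varphi$ and $\psi$ lie in the same family.
- **(F3)** $\operatorname{Deg}_\varphi=\sum_\psi\{\varphi,\psi\}\operatorname{Feg}_\psi$.

For Weyl groups it comes from finite reductive groups [L1]. For the other groups, Lusztig and Malle wrote it down case by case [L2, GM]. Galashin, Lam, Trinh and Williams [GLTW] base their enumeration of rational noncrossing objects on (F1)–(F3). They point out that there is no uniform definition of the pairing, and that the proofs of its properties are not uniform even for Weyl groups.

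**Problem 1.** Define $\{\,,\}$ and prove (F1)–(F3) uniformly for all finite Coxeter groups.

For Weyl groups, Trinh [T2] and Brosnan–Hong–Lee [BHL] recently showed that the pairing governs the monodromy of Lusztig varieties. They use [AN] and Lusztig's multiplicity formula for character sheaves. A conjecture of Lusztig describes the full Fourier matrices by Drinfeld centres. Rogel and Thiel [RT] verified it for dihedral groups and some cells of type $H$, but not for the large cell of $H_4$.

Gomi [Go] used the pairing to define a Markov trace on $H$. Up to normalization, it is
$$h\longmapsto\sum_{\varphi,\psi}\{\varphi,\psi\}\,\varphi_v(h)\,\mathcal P_\psi,\qquad \mathcal P_\psi=\frac1{|W|}\sum_{x\in W}\psi(x)\frac{\det(1+aqx)}{\det(1-qx)}.$$

**Problem 2.** Is the Hochschild homology of a Soergel bimodule free over $R$, with Poincaré series given by Gomi's trace?

Webster and Williamson [WW] proved this for Weyl groups using character sheaves, answering a question of J. Michel. Li [Li] proved it for dihedral groups by direct computation, after earlier work of Lasy (see [Ro]). To my knowledge, types $H_3$ and $H_4$ have remained open.

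### 1.2 New results

Boretsky, Hodges, Lesnevich, McAllister and Pappe [BHLMP] showed that splines with a dot action can replace the missing Hessenberg varieties of a dihedral group. We apply this idea to splines with coefficients in a Soergel bimodule $B$.

Write $Q\otimes_RB=\bigoplus_{x\in W}B_Q^x$, where $bf=x(f)b$ on $B_Q^x$. The *stalk* $B^x$ is the image of the projection $B\to B^x_Q$, $b\mapsto b_x$. Define
$$I_r(B)=\{b_e: b\in B,\ b_r\in\alpha_rB^r\}\subseteq B^e,$$
$$M(B)=\{m:W\to B^e\mid m(x)-m(xr)\in I_r(B)\text{ for all }x\text{ and all reflections }r\}.$$
The *dot action* is $(w\cdot m)(x)=m(w^{-1}x)$. The ring $R$ acts *pointwise*, and also by the *twisted* action $(f*m)(x)=x^{-1}(f)\,m(x)$. Put $L(B)=M(B)/R_+*M(B)$, and let $\Theta_\psi(B)$ be the graded multiplicity of $\psi$ in $L(B)$.

**Theorem A.** The module $M(B)$ is free for both actions of $R$. There is a unique matrix of constants $\langle\varphi,\psi\rangle$ such that
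$$\Theta_\psi(B)=\sum_\varphi\langle\varphi,\psi\rangle\,\varphi_v([B])\qquad\text{for all Soergel bimodules }B.$$
It satisfies (F1), (F2) and (F3).

**Theorem B.** Each $HH_p(R,B)$ is a free $R$-module isomorphic to $(M(B)\otimes\Lambda^pV)^W$, and
$$\sum_pa^p\operatorname{grdim}HH_p(R,B)=\sum_{\varphi,\psi}\langle\varphi,\psi\rangle\,\varphi_v([B])\,\mathcal P_\psi .$$

**Theorem C.** For every finite Coxeter group, $\langle\varphi,\psi\rangle=\{\varphi,\psi\}$.

These theorems solve both problems. The proofs of Theorems A and B use neither geometry nor the classification. Theorem C compares our matrix with one defined case by case, so its proof has cases, but it needs no computer. We treat the truncated transform only, not the larger matrix indexed by all unipotent characters.

**Corollary D.** For every finite $W$ and all $w,\psi$, the Laurent polynomial $\sum_\varphi\{\varphi,\psi\}\varphi_v(b_w)$ is a nonnegative integer combination of the quantum integers $v^{m-1}+v^{m-3}+\dots+v^{1-m}$.

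If $w$ is rationally smooth, then $m\mapsto(x\mapsto x(m(x)))$ identifies $M(B_w)$, up to shift, with the usual spline module for the roots $\{\alpha_r:r\le w\}$. All modules in [BHLMP] arise this way.

### 1.3 Method and credit

From [BHLMP] we take the use of splines, flow-up arguments and equivariant freeness in place of geometry. The dot action is due to Tymoczko, and the edge conditions come from moment graph sheaves [BM, Fi].

We identify $M(B)$ with a categorical trace, which for $B=R$ was computed in [EL, GHW]. We deform this trace by a parameter, as in [BPW]. The key step is a two-parameter reciprocity law, modelled on Lefschetz reciprocity and secondary traces [Po, BN]. It proves at once that $\langle\,,\rangle$ is constant and symmetric. For Weyl groups, a geometric analogue of the isomorphism in Theorem B appears in [T1].

## 2. Soergel bimodules

Let $\mathcal S$ be the category of Soergel bimodules. "Hom" includes maps of all degrees, and $|f|$ is the degree of $f$. We write $XY=X\otimes_RY$, $Bf=\mathrm{id}_B\otimes f$ and $fC=f\otimes\mathrm{id}_C$. Let $R_x$ be $R$ with right action twisted by $x$.

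List $W$ as $x_1,x_2,\dots$ by nondecreasing length. For a graded $R\otimes_{R^W}R$-module $X$ that is free of finite rank over $R$, put
$$X_{\ge j}=X\cap\bigoplus_{i\ge j}X_Q^{x_i},\qquad X_{[j]}=X_{\ge j}/X_{\ge j+1}.$$
Let $\mathcal F$ be the class of those $X$ for which each $X_{[j]}$ is a sum of shifts of $R_{x_j}$. We use the following results of Soergel [So, §§5–6] and Elias–Williamson [EW1].

**(S1)** The split Grothendieck ring of $\mathcal S$ is the integral form of $H$, with $[B_w]=b_w$ and $[B(-1)]=v[B]$. At $v=1$ we have $[B]=\sum_x(\dim B_Q^x)\,x$. The bimodule $B_w$ is supported on $\{x\le w\}$ and has rank one at $w$. The bimodule $B_{w_0}$ is a shift of $R\otimes_{R^W}R$. Every $B$ has a two-sided dual $B^\vee$, with $B_w^\vee=B_{w^{-1}}$.

**(S2)** Stalks are free over $R$, and $B^e$ has graded rank $\tau([B])$.

**(S3)** If $B\in\mathcal S$ and $X\in\mathcal F$, then $BX\in\mathcal F$. For $X\in\mathcal F$ and $Y\in\mathcal S$, the module $\operatorname{Hom}(X,Y)$ is free over $R$, with graded rank additive in the layers $X_{[j]}$. Consequently $\operatorname{Hom}(-,Y)$ is exact on
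$$0\to X_{\ge j}\to X\to X/X_{\ge j}\to0.\tag{1}$$

Let $\sigma$ exchange the left and right actions. It is an autoequivalence of $\mathcal S$ that fixes each $B_s$ and reverses tensor products. Since $e$ and the reflections are their own inverses, $M(\sigma B)=M(B)$.

An irreducible character of $H$ is determined by its specialization at $v=1$. Hence $\bar\psi_v([C])=\psi_v([\sigma C])$, where $\bar\psi$ is the dual character. For the same reason $\psi_{v^{-1}}([C])=\psi_v([C])$ when $C$ is a Bott–Samelson bimodule $B_{s_1}\cdots B_{s_l}$, whose class is bar-invariant.

For a height one prime $\mathfrak p\subset R$, put $O=R_{\mathfrak p}$, $X_{\mathfrak p}=O\otimes_RX$ and $O_x=(R_x)_{\mathfrak p}$. If $\mathfrak p=(\alpha_r)$, also put
$$Z=O\otimes_{R^r}R\cong\{(c,c')\in O^2:c\equiv c'\bmod\alpha_r\},\qquad Z_x=ZR_x.$$
The following lemma is well known.

**Lemma 2.1.** Let $X\in\mathcal S$. If $\mathfrak p$ contains no root, then $X_{\mathfrak p}$ is a sum of modules $O_x$. If $\mathfrak p=(\alpha_r)$, then $X_{\mathfrak p}$ is a sum of modules $O_x$ and $Z_x$ with $x<rx$. Each listed module occurs for some $X$.

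*Proof.* Distinct $x,y\in W$ induce the same map $R\to R/\mathfrak p$ exactly when $\mathfrak p=(\alpha_r)$ and $y=rx$. So $O\otimes_{R^W}R$ is a product of copies of $O$ in the first case. In the second case it is a product of copies of $Z$, one for each pair $\{x,rx\}$.

An $O$-free $Z$-module is the fibre product of its two projections over a common quotient killed by $\alpha_r$. Choosing compatible bases splits it into copies of $Z_x$, $O_x$ and $O_{rx}$.

Suppose $O_{rx}$ is a summand of $X_{\mathfrak p}$, with $x<rx=x_j$. Apply (S3) to the sequence (1) for $B_{w_0}$ and localize. Then an isomorphism from $(0,\alpha_rO)\subset Z_x$ onto $O_{rx}$ would extend to $Z_x$, which is impossible.

Finally, $O_x$ occurs for $X=B_x$ and $Z_x$ occurs for $X=B_{w_0}$. ∎

By the lemma and (S2), $b_e\mapsto b_r$ is a well-defined map $B^e\to B^r/\alpha_rB^r$ with kernel $I_r(B)$. Its target is free over $R/\alpha_r$, so membership in $I_r(B)$ can be tested at $\mathfrak p=(\alpha_r)$. There, a summand $O$ of $B_{\mathfrak p}$ contributes $O$ to $I_r(B)_{\mathfrak p}$, and a summand $Z$ contributes $\alpha_rO$.

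## 3. Traces and their flow-up filtration

Put $A=\operatorname{End}(\bigoplus_wB_w)$. We regard graded $A$-modules as graded linear functors on $\mathcal S$. Right multiplication makes $R$ central in $A$, and $A$ is free of finite rank over $R$. Put $A^{\rm en}=A\otimes_{\mathbb C}A^{\rm op}$ and $E=A\otimes_RA^{\rm op}$. Define
$$h_j(Y)=\operatorname{Hom}(R_{x_j},Y),\qquad D_j(X)=\operatorname{Hom}(X_{[j]},R_{x_j}).$$
Both are free over $R$.

**Lemma 3.1.**

1. The bimodule $A$ has a filtration with layers $h_j\otimes_RD_j$.
2. $A$ has a finite resolution by finitely generated graded projective $A^{\rm en}$-modules. In particular, $A$ has finite global dimension.
3. For $X\in\mathcal F$, the natural map $D_j\otimes^{L}_A\operatorname{Hom}(X,-)\to D_j(X)$ is a quasi-isomorphism.

*Proof.* (1) Filter $\operatorname{Hom}(X,Y)$ by the submodules $\operatorname{Hom}(X/X_{\ge j+1},Y)$. By (S3), the layers are $\operatorname{Hom}(X_{[j]},Y)=h_j(Y)\otimes_RD_j(X)$.

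(2) By (1) and (S1), the projective $\operatorname{Hom}(B_{x_j},-)$ is filtered by one shift of $h_j$ and by shifts of $h_i$ with $i<j$. By induction, $h_j$ has finite projective dimension. So does $D_j$, using $\operatorname{Hom}(-,B_{x_j})$. The Koszul complex $h_j\otimes_{\mathbb C}D_j\otimes\Lambda^\bullet V$ resolves $h_j\otimes_RD_j$. Thus $A$ has finite projective dimension over the Noetherian ring $A^{\rm en}$.

(3) For $X\in\mathcal S$ this is Yoneda's lemma. Both $X\mapsto\operatorname{Hom}(X,-)$ and $D_j$ are exact on the sequence (1). So if the claim holds for two of its terms, it holds for the third. Assume it for modules supported on $x_1,\dots,x_{i-1}$. Since $(B_{x_i})_{\ge i}$ is a shift of $R_{x_i}$, it follows for $R_{x_i}$, and then for all modules supported on $x_1,\dots,x_i$. ∎

Let $k$ be a commutative $\mathbb C[t^{\pm1}]$-algebra. For $B\in\mathcal S$, let $F_k$ be the bimodule $(X,Y)\mapsto k\otimes\operatorname{Hom}(X,BY)$, in which precomposition with a map $g$ is multiplied by $t^{|g|}$. Put
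$$\mathcal T_k(B)=HH_0(A,F_k).$$
This graded $k$-module is generated by classes $[f]$ of maps $f:X\to BX$, linear in $f$, subject to
$$[Bg\circ f]=t^{|g|}[f\circ g]\qquad(g:X'\to X,\ f:X\to BX').\tag{2}$$
The rule $[f]\cdot[C]=[fC]$ makes $\mathcal T_k(B)$ a right $H$-module, with $v$ acting as $t$. Indeed, (2) shows that $[fC]$ is additive in $C$ and that $[f\,C(-1)]=t[fC]$. This action preserves degrees.

Put $\bar F_k=F_k/F_kR_+$ and $\bar{\mathcal T}_k(B)=A\otimes_E\bar F_k=\mathcal T_k(B)/\mathcal T_k(B)R_+$. We omit the subscript when $k=\mathbb C$ and $t=1$.

**Proposition 3.2.**

1. $\mathcal T(B)$ is a free right $R$-module of rank $|W|\dim B_Q^e$.
2. $HH_p(A,F)\cong\mathcal T(B)\otimes\Lambda^pV$, naturally in $B$.
3. $\bar{\mathcal T}_k(B)$ is graded free of finite rank over $k$.
4. If $k$ is a field and $t^2\ne1$, then $\mathcal T_k(B)=\bar{\mathcal T}_k(B)$ and $HH_p(A,F_k)=0$ for $p>0$.

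*Proof.* Tensoring projective resolutions of $h_j$ and $D_j$ over $R$ gives a projective $E$-resolution of $h_j\otimes_RD_j$. By Yoneda and adjunction, the derived tensor product of $F$ with $h_j$ is the functor
$$Y\mapsto h_j(BY)=\operatorname{Hom}(B^\vee R_{x_j},Y).$$
Lemma 3.1(3) now gives
$$(h_j\otimes_RD_j)\otimes^L_EF\simeq K_j:=D_j(B^\vee R_{x_j}).$$
This is a free $R$-module of rank $\dim B^e_Q$ in homological degree zero. By Lemma 3.1(1), $A\otimes_E^LF$ is concentrated in degree zero, and $\mathcal T(B)$ is filtered by the $K_j$. This is the analogue of a flow-up basis, and it proves (1).

The twist by $t$ can be absorbed into $k\otimes h_j$ by the map $t^{\deg}$. Reducing the same computation modulo $R_+$ therefore gives
$$(h_j\otimes_RD_j)\otimes_E^L\bar F_k\simeq k\otimes K_j/K_jR_+.$$
So $A\otimes^L_E\bar F_k$ is also concentrated in degree zero, and (3) holds.

For (2) and (4), use the change of rings spectral sequence
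$$\operatorname{Tor}^E_i\bigl(A,\operatorname{Tor}_p^{A^{\rm en}}(E,F_k)\bigr)\Longrightarrow HH_{i+p}(A,F_k).$$
The inner Tor is the Koszul homology of the free $R$-module $F_k$ for the operators $(1-t^2)\xi$, $\xi\in V$. When $t=1$ it is $F\otimes\Lambda^pV$. When $1-t^2$ is invertible it is $\bar F_k$, in degree zero. In both cases only $i=0$ contributes. ∎

The ring $R$ also acts on $\mathcal T(B)$ through left multiplication on $B$. The two actions agree on $R^W$. So $\mathcal T(B)$ has depth $n$ for the left action, and is free for it too.

## 4. Traces are splines

A map $f:X\to BX$ has, for each $y\in W$, a component $X_Q^y\to B_Q^e\otimes_QX_Q^y$. Let $\operatorname{tr}_y(f)\in B^e_Q$ be its partial trace over $X_Q^y$. Define
$$\operatorname{loc}:\mathcal T(B)\to\operatorname{Fun}(W,B_Q^e),\qquad\operatorname{loc}[f](x)=\operatorname{tr}_{x^{-1}}(f).$$

**Proposition 4.1.** The map $\operatorname{loc}$ is an isomorphism $\mathcal T(B)\to M(B)$. It takes the left and right $R$-actions to the pointwise and twisted actions. It takes the right action of $y\in W$ to the dot action of $y^{-1}$.

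*Proof.* The statements about $R$ are immediate. Since $(XC)_Q^z=\bigoplus_yX_Q^{zy^{-1}}\otimes C_Q^y$, we have
$$\operatorname{loc}[fC](x)=\sum_y\dim C_Q^y\cdot\operatorname{loc}[f](yx).$$
By (S1), this is the statement about $W$.

We next compute the image at $\mathfrak p=(\alpha_r)$. Hom commutes with localization, and only summands $B'\in\{O,Z\}$ of $B_{\mathfrak p}$ contribute to $B^e_Q$. So the localized image is spanned by partial traces of maps $N\to B'\otimes_ON$, where $N\in\{O_x,Z_x\}$ and $x<rx$. The possible pairs $(\operatorname{tr}_x,\operatorname{tr}_{rx})$ are:

| | $N=O_x$ | $N=Z_x$ |
|---|---|---|
| $B'=O$ | $(O,0)$ | pairs congruent mod $\alpha_r$ |
| $B'=Z$ | $(\alpha_rO,0)$ | pairs congruent mod $\alpha_r$ |

For the last entry, the map $1\mapsto c_1\otimes c_2\otimes c_3\in O\otimes_{R^r}R\otimes_{R^r}R$ has partial traces $(c_1c_2c_3,\ c_1c_2\,r(c_3))$.

Thus a summand $O$ imposes no condition on the edge $\{x^{-1},x^{-1}r\}$, and a summand $Z$ imposes congruence modulo $\alpha_r$. These are the conditions defining $M(B)_{\mathfrak p}$. At other height one primes, both the image and $M(B)$ localize to $\operatorname{Fun}(W,B^e_{\mathfrak p})$.

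By Proposition 3.2(1) the ranks agree, so $\operatorname{loc}$ is injective. Its image is free, and hence is the intersection of its height one localizations. The same intersection property holds for $M(B)$, by (S2) and the remark after Lemma 2.1. So the image equals $M(B)$. ∎

This proves the freeness in Theorem A. It also gives $\bar{\mathcal T}(B)=L(B)$. An equivariant section of $M(B)\to L(B)$ gives an isomorphism of graded $W$-modules
$$M(B)\cong R\otimes L(B).\tag{3}$$

**Corollary 4.2.** If $k$ is a field containing $\mathbb C(t)$, the graded $H$-character of $\mathcal T_k(B)$ is $\sum_\psi\Theta_\psi(B)\,\bar\psi_t$.

*Proof.* Let $k_0=\mathbb C[t^{\pm1}]$. By Proposition 3.2(3),(4), the kernel of $\mathcal T_{k_0}(B)\to\bar{\mathcal T}_{k_0}(B)$ is the $k_0$-torsion submodule. So $H$ acts on the free module $\bar{\mathcal T}_{k_0}(B)$. Its fibre over $k$ is $\mathcal T_k(B)$. Its fibre at $t=1$ is $L(B)$, with $y$ acting as $y^{-1}$. Specializing characters proves the claim. ∎

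## 5. Reciprocity

Let $t,u$ be indeterminates and $\mathbb K=\mathbb C(u)((t^{-1}))$.

**Theorem 5.1.** For Bott–Samelson bimodules $B$ and $C$,
$$\sum_\psi\Theta_\psi(B)(u)\,\psi_t([C])=\sum_\varphi\Theta_\varphi(C)(t^{-1})\,\varphi_u([B]).\tag{4}$$

We first set up a trace for infinite matrices. Call a functor *free* if it has the form $N=\bigoplus_\lambda\operatorname{Hom}(Y_\lambda,-)\,\chi_\lambda$. Here the $Y_\lambda$ come from a finite set of objects, $\chi_\lambda$ is a symbol of degree $m_\lambda$, and only finitely many $m_\lambda$ lie below any bound.

A homogeneous natural map $\theta:N\to N(B-)$ has matrix entries $\theta_{\mu\lambda}:Y_\mu\to BY_\lambda$. Put
$$\operatorname{Tr}\theta=\sum_\lambda t^{-m_\lambda}[\theta_{\lambda\lambda}]\in\mathcal T_{\mathbb K}(B).$$
The diagonal entries all have degree $|\theta|$, so they lie in a fixed finite-dimensional complex vector space. Hence the sum converges $t^{-1}$-adically.

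**Lemma 5.2.** Let $N_\bullet$ be a bounded exact complex of free functors, with differential of degree zero. For a homogeneous chain map $\theta:N_\bullet\to N_\bullet(B-)$, we have $\sum_p(-1)^p\operatorname{Tr}\theta_p=0$.

*Proof.* Let $g:N\to N'$ have degree zero, and let $\eta:N'\to N(B-)$ be homogeneous. The entry $g_{\mu\lambda}:Y'_\mu\to Y_\lambda$ has degree $m_\lambda-m'_\mu$. By (2),
$$t^{-m_\lambda}[Bg_{\mu\lambda}\circ\eta_{\lambda\mu}]=t^{-m'_\mu}[\eta_{\lambda\mu}\circ g_{\mu\lambda}].$$
Hom spaces are bounded below in degree, so $|m_\lambda-m'_\mu|$ is bounded on the nonzero terms. The double sum therefore converges and can be rearranged. This gives $\operatorname{Tr}(\eta g)=\operatorname{Tr}(g\eta)$.

The complex consists of projectives, so it has a contracting homotopy $h$. Then $\theta=d\theta h+\theta hd$, and the two alternating traces cancel. ∎

*Proof of Theorem 5.1.* We compute one alternating trace in two ways.

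**Step 1: a resolution of the diagonal.** By Lemma 3.1(2), the bimodule $\operatorname{Hom}(X,Y)$ has a finite projective resolution
$$P(X,Y)=\bigoplus_i\operatorname{Hom}(Y_i,Y)\otimes_{\mathbb C}\operatorname{Hom}(X,X_i).$$
Let $\epsilon_i=\pm1$ be the homological parity of the $i$th summand. Lift the map $\operatorname{Hom}(X,Y)\to\operatorname{Hom}(BX,BY)$ to a degree zero chain map $\Phi:P(X,Y)\to P(BX,BY)$. Write the $i$th component of $\Phi(\mathrm{id}_{Y_i}\otimes\mathrm{id}_{X_i})$ as
$$\sum_lf_{il}\otimes g_{il},\qquad f_{il}:Y_i\to BY_i,\quad g_{il}:BX_i\to X_i,\quad|f_{il}|+|g_{il}|=0.$$
For homogeneous $f:X\to BX$, define
$$c_{il}(f)=\sum_mt^{-m}\operatorname{tr}\bigl(\chi\mapsto g_{il}\circ B\chi\circ f\ \big|\ \operatorname{Hom}^m(X,X_i)\bigr),$$
interpreted as zero if this operator has nonzero degree. Cyclicity of the ordinary trace shows that $c_{il}$ respects (2). So it is a linear form on $\mathcal T_{\mathbb K}(B)$.

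**Step 2: the first computation.** Fix $f:X\to BX$. Apply Lemma 5.2 to the augmented complex $P(X,-)\to\operatorname{Hom}(X,-)$, with $\theta$ equal to $\Phi$ followed by precomposition with $f$. This gives
$$[f]=\sum_{i,l}\epsilon_i\,c_{il}(f)\,[f_{il}].$$
Consequently, any endomorphism $\Psi$ of the finite-dimensional space $\mathcal T_{\mathbb K}(B)$ has trace $\sum\epsilon_i\,c_{il}(\Psi[f_{il}])$. Take $\Psi[f]=u^{|f|}[fC]$. By Corollary 4.2,
$$\sum_\psi\Theta_\psi(B)(u)\,\bar\psi_t([C])=\sum_{i,l}\epsilon_i\,u^{|f_{il}|}\,c_{il}(f_{il}C).\tag{5}$$

**Step 3: the second computation.** Let $G$ be the bimodule $(Y,X)\mapsto\mathbb C(u)\otimes\operatorname{Hom}(YC,X)$, with precomposition twisted by $u^{\deg}$. Consider the complex
$$P\otimes_{A^{\rm en}}G=\bigoplus_i\mathbb C(u)\otimes\operatorname{Hom}(Y_iC,X_i).$$
It has the chain endomorphism $\pi\otimes\chi\mapsto\Phi(\pi)\otimes B\chi$. The $i$th diagonal block of this endomorphism is
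$$\chi\longmapsto\sum_lu^{|f_{il}|}\,g_{il}\circ B\chi\circ(f_{il}C).$$
So the right side of (5) is its alternating trace, with internal degree $m$ weighted by $t^{-m}$. Each internal degree is finite-dimensional, so we may compute this trace on homology.

Since $\sigma(C^\vee)=C$, we have
$$\operatorname{Hom}(YC,X)=\operatorname{Hom}(Y,XC^\vee)=\operatorname{Hom}(\sigma Y,C\,\sigma X).$$
By Proposition 3.2(4), the homology is $\mathcal T_{\mathbb C(u)}(C)$, with parameter $u$, concentrated in homological degree zero. The induced map $[\chi]\mapsto[B\chi]$ becomes the right action of $[\sigma B]$. By Corollary 4.2, the right side of (5) equals
$$\sum_\varphi\Theta_\varphi(C)(t^{-1})\,\bar\varphi_u([\sigma B])=\sum_\varphi\Theta_\varphi(C)(t^{-1})\,\varphi_u([B]).$$
Finally, replace $C$ by $\sigma C$ and use $M(\sigma C)=M(C)$. This gives (4). ∎

## 6. Proof of Theorem A

**Existence and (F1).** Since $M$ is additive and commutes with shifts, each $\Theta_\psi$ is a $\mathbb C[v^{\pm1}]$-linear function on $H$. Bott–Samelson classes span $H$. Fix $\psi$, and choose a $\mathbb C(t)$-linear combination of these classes on which $\psi_t$ is 1 and the other irreducible characters vanish. Taking that combination of the identities (4) gives
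$$\Theta_\psi(B)(u)=\sum_\varphi\langle\varphi,\psi\rangle\,\varphi_u([B]),\qquad\langle\varphi,\psi\rangle\in\mathbb C(t).$$
The left side does not involve $t$, and the $\varphi_u$ are linearly independent. So the coefficients are unique and lie in $\mathbb C$. Substitute back into (4), using $\psi_{t^{-1}}([C])=\psi_t([C])$:
$$\sum_{\varphi,\psi}\langle\varphi,\psi\rangle\,\varphi_u([B])\,\psi_t([C])=\sum_{\varphi,\psi}\langle\psi,\varphi\rangle\,\varphi_u([B])\,\psi_t([C]).$$
Linear independence gives (F1).

**(F3).** The invariant splines are the constant ones, so $M(B)^W=B^e$. By (S2) and (3),
$$\frac{\tau([B])}{(1-q)^n}=\sum_\psi\Theta_\psi(B)\frac{\operatorname{Feg}_\psi(q)}{(1-q)^n\,W(q)}.$$
Comparing coefficients of $\varphi_v$ gives (F3).

**(F2).** Let $\Omega\subseteq W$ be such that $H_\Omega=\operatorname{span}\{b_w:w\in\Omega\}$ is a two-sided ideal. Let $\mathcal S_\Omega$ be the corresponding additive subcategory, and let $\operatorname{Irr}_\Omega$ consist of those $\varphi$ for which $\varphi_v$ is nonzero on $H_\Omega$. As $X^\vee$ is a summand of $X^\vee XX^\vee$, the category $\mathcal S_\Omega$ is closed under duals. Hence $\Omega=\Omega^{-1}$, and $\operatorname{Irr}_\Omega$ is closed under $\varphi\mapsto\bar\varphi$.

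For $y\notin\Omega$, resolve the simple contravariant module at $B_y$ by $\operatorname{Hom}(-,C_y)$, where $C_y$ is a bounded complex in $\mathcal S$. This is possible by Lemma 3.1(2). For $X\in\mathcal S_\Omega$ and any $Y$, the complex
$$\operatorname{Hom}(Y,XC_y)=\operatorname{Hom}(X^\vee Y,C_y)$$
is exact. So $XC_y$ is contractible, and $H_\Omega[C_y]=0$. The classes $[C_y]$ are linearly independent, because $\operatorname{Hom}(B_x,C_y)$ has graded Euler characteristic $\delta_{xy}$. By dimension, they span the ideal complementary to $H_\Omega$ over $\mathbb C(v)$.

Now let $B\in\mathcal S_\Omega$. By (2), $[Bf]=t^{|f|}[f]$. So $\mathcal T_{\mathbb K}(B)$ is spanned by classes of maps $f:X\to BX$ with $X\in\mathcal S_\Omega$. For such $f$, Lemma 5.2 applied to $\operatorname{Hom}(XC_y,-)$ gives $[f]\cdot[C_y]=0$. Thus the complementary ideal kills $\mathcal T_{\mathbb K}(B)$.

By Corollary 4.2, $\Theta_\psi$ vanishes on $H_\Omega$ whenever $\psi\notin\operatorname{Irr}_\Omega$. Therefore $\langle\varphi,\psi\rangle=0$ for $\varphi\in\operatorname{Irr}_\Omega$ and $\psi\notin\operatorname{Irr}_\Omega$. Any two families are separated by some $\Omega$, in one order or the other. With (F1), this proves (F2). ∎

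## 7. Proof of Theorem B

**Freeness.** Let $\mathcal R$ be the category of graded free left $R$-modules of finite rank. Consider the functors
$$\mathcal R\xrightarrow{\ N\mapsto N\otimes_{R^W}R\ }\mathcal S\xrightarrow{\ \text{forget}\ }\mathcal R.$$
Both commute with $B\otimes_R-$. So they induce maps between the Hochschild complexes
$$\bigoplus\operatorname{Hom}(X_0,X_1)\otimes\dots\otimes\operatorname{Hom}(X_p,BX_0)$$
of these categories. By Morita invariance, we obtain
$$HH_p(R,B)\to HH_p(A,F)\to HH_p(R,B).$$
These maps are natural in $B$, so they are linear for the left action of $R$.

Choose a basis of $R$ over $R^W$. The composite functor then sends elements of $R$ and of $B$ to scalar matrices of size $|W|$. The Morita isomorphism is the generalized matrix trace, so the composite map is multiplication by $|W|$. By Proposition 3.2(2), $HH_p(R,B)$ is a graded summand of the free module $\mathcal T(B)\otimes\Lambda^pV$. Hence it is free.

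**Identification.** The map
$$HH_p(R,B)\to HH_p(R,B^e)=B^e\otimes\Lambda^pV$$
is an isomorphism over $Q$, and so is injective. We compute its image at a height one prime, using Lemma 2.1 and the Koszul complex for the operators $\xi\otimes1-1\otimes\xi$, $\xi\in V$.

- On a summand whose support does not contain $e$, one of these operators is invertible. Such a summand contributes nothing.
- A summand $O$ contributes all of $O\otimes\Lambda^pV$.
- On a summand $Z$, the operators from $V^r$ vanish, and the operator from $\alpha_r$ is multiplication by $(0,2\alpha_r)$. Its kernel is $(\alpha_rO,0)$ and its cokernel is $O$. So the contribution is $(O\otimes\Lambda^pV^r)\oplus(\alpha_rO\otimes\alpha_r\wedge\Lambda^{p-1}V^r)$.

A free module is the intersection of its height one localizations. Therefore
$$HH_p(R,B)=\{\omega\in B^e\otimes\Lambda^pV:\ \omega-(1\otimes r)\omega\in I_r(B)\otimes\Lambda^pV\text{ for all }r\}.$$
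The map $\omega\mapsto(x\mapsto(1\otimes x)\omega)$ identifies this module with $(M(B)\otimes\Lambda^pV)^W$. The Poincaré series follows from (3), Theorem A and Molien's formula. ∎

By adjunction and the self-duality of the Koszul complex, $\operatorname{Ext}^p_{R\otimes R}(B,B')$ is a shift of $HH_{n-p}(R,B^\vee B')$. So all Ext groups between Soergel bimodules are free right $R$-modules as well.

## 8. Proof of Theorem C

We have $M(B\boxtimes B')=M(B)\otimes M(B')$. So both pairings are multiplicative under products of groups, and we may assume that $W$ is irreducible.

### 8.1 Weyl groups

Let $\mathsf T\subset\mathsf B\subset\mathsf G$ be a maximal torus and a Borel subgroup in a complex adjoint group with Weyl group $W$. Let $\mathcal K$ be the intersection complex of $\overline{\mathsf Bw\mathsf B}$, shifted so that $B:=B_w=H^*_{\mathsf B\times\mathsf B}(\mathsf G,\mathcal K)$. Restriction to the cell $\mathsf Bx\mathsf B$ is the surjection $B\to B^x$ [BM].

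For regular $g\in\mathsf T$, the map $h\mapsto h^{-1}gh$ induces a map of stacks
$$\gamma:\mathsf T\backslash\mathsf G/\mathsf B\to\mathsf B\backslash\mathsf G/\mathsf B.$$
We use the following theorem ([T2, Theorem 1.1] and [BHL], with [AN]). The spaces $H^*(\mathsf G/\mathsf B,\gamma^*\mathcal K)$ are the shifted intersection cohomology groups of the Lusztig varieties. They lie in degrees of one parity and form local systems on the regular semisimple locus of $\mathsf G$. The monodromy factors through $W$, with graded character
$$\sum_{\varphi,\psi}\{\varphi,\psi\}\,\varphi_v(b_w)\,\psi.\tag{6}$$

By parity, $M'=H^*_{\mathsf T}(\mathsf G/\mathsf B,\gamma^*\mathcal K)$ is free over $R$, and $M'/R_+M'$ is the ordinary cohomology. The map $\gamma$ sends every fixed point $x$ into the identity cell. So localization embeds $M'$ in $\operatorname{Fun}(W,B^e)$, with the twisted $R$-action. As $g$ varies, this embeds a local system $N_{\mathsf G}(\mathsf T)$-equivariantly in a constant one, on which $W$ permutes the fixed points. Hence the monodromy action is the dot action.

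We claim that $M'\subseteq M(B)$. Let $m\in M'$, and let $\mathsf C$ be the $\mathsf T$-stable curve joining $x$ and $xr$. Let $U$ be the root subgroup for the negative root of $r$, so that $\mathsf C\setminus\{xr\}=\dot xU\mathsf B/\mathsf B$. Put $g_x=\dot x^{-1}g\dot x$. On this line, $\gamma$ is given by
$$\dot xz\mathsf B\longmapsto z^{-1}g_xzg_x^{-1}\mathsf B\qquad(z\in U).$$
Since $g$ is regular, this is an isomorphism onto $U\mathsf B/\mathsf B$.

Choose $b,b'\in B$ with $b_e=m(x)$ and $b'_e=m(xr)$. The line $\mathsf C\setminus\{xr\}$ contracts to $x$, so $m=\gamma^*b$ on it. Likewise $m=\gamma^*b'$ on $\mathsf C\setminus\{x\}$. Hence $b-b'$ vanishes on the $\mathsf T$-orbit $(U\setminus\{1\})\mathsf B/\mathsf B\subset\mathsf Br\mathsf B/\mathsf B$. The equivariant cohomology of $\mathcal K$ on this orbit is $B^r/\alpha_rB^r$. So $m(x)-m(xr)\in I_r(B)$, which proves the claim.

Both pairings satisfy (F3). Setting $q=1$ there shows that $M'$ and $M(B)$ both have graded rank $\sum_\varphi\operatorname{Deg}_\varphi(1)\varphi_v(b_w)$. So $M'=M(B)$. Comparing (6) with Theorem A for all $w$ shows that the pairings agree.

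### 8.2 Noncrystallographic groups

The pairing $\{\,,\}$ satisfies (F1)–(F3); see [GM] and [GLTW]. So the difference $\delta=\langle\,,\rangle-\{\,,\}$ is symmetric, and each of its rows is a linear relation among the fake degrees of one family.

**Type $I_2(m)$.** The only family with more than one member consists of all characters except the trivial and sign characters. Its two-dimensional members have fake degrees $q^j+q^{m-j}$, $1\le j<m/2$. These are independent, so $\delta=0$ for odd $m$.

For even $m$ there are also two linear characters $\varepsilon',\varepsilon''$, each of fake degree $q^{m/2}$. So $\delta$ is a multiple of $(\varepsilon'-\varepsilon'')\otimes(\varepsilon'-\varepsilon'')$. Lusztig's matrix has $\{\varepsilon',\varepsilon'\}-\{\varepsilon',\varepsilon''\}=1$ [L2, GM].

On our side, $M(B_s)$ is induced from the splines on $\{e,s\}$. These have a basis for the twisted action consisting of the $s$-invariant constants $1$ and $\alpha_s$. Put $\pi_s=\operatorname{Ind}_{\{e,s\}}^W1$. Then
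$$L(B_s)=(v+v^{-1})\pi_s,\qquad\sum_\varphi\varphi_v(b_s)\,\varphi=(v+v^{-1})\pi_s.$$
So our matrix fixes $\pi_s$ for both simple reflections. It therefore fixes their difference $\pm(\varepsilon'-\varepsilon'')$. Hence $\delta=0$.

**Types $H_3$ and $H_4$.** We use the known list of families [AL, GP]. With one exception, each family has at most two members, and their fake degrees have distinct lowest exponents. The exception consists of the sixteen characters of $H_4$ fixed by tensoring with the sign character. The next lemma therefore finishes the proof.

**Lemma 8.1.** The fake degrees of these sixteen characters are linearly independent.

*Proof.* The rotation subgroup of $H_4$ is $(\Gamma\times\Gamma)/\{\pm1\}$, where $\Gamma$ is the binary icosahedral group. The other coset swaps the factors. Label the irreducible representations of $\Gamma$ by dimension. The McKay graph is the chain $1-2-3-4-5-6-4'-2'$, with $3'$ attached to $6$.

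The sixteen characters are induced from $i\boxtimes j$, where $\{i,j\}$ is a two-element subset of $\{1,3,3',4',5\}$ or of $\{2,2',4,6\}$. The spherical harmonics of degree $d$ form the representation $S^d\boxtimes S^d$, where $S^d=\operatorname{Sym}^d\mathbb C^2$. Let $m_i(d)$ be the multiplicity of $i$ in $S^d$. Up to a common factor, the sixteen fake degrees are the series $\sum_dm_i(d)m_j(d)q^d$.

So we must show, for each parity of $d$, that a quadratic form without square terms that vanishes on all the vectors $m(d)$ is zero. The recursion $S^{d+1}=S^1\otimes S^d-S^{d-1}$ gives:

| $d$ | 6 | 8 | 16 | 10 | 14 | 22 | 12 | 20 | 24 | 30 |
|---|---|---|---|---|---|---|---|---|---|---|
| $m_1$ | 0 | 0 | 0 | 0 | 0 | 0 | 1 | 1 | 1 | 1 |
| $m_3$ | 0 | 0 | 0 | 1 | 1 | 2 | 1 | 1 | 1 | 2 |
| $m_{3'}$ | 1 | 0 | 1 | 1 | 1 | 1 | 0 | 1 | 1 | 2 |
| $m_{4'}$ | 1 | 1 | 1 | 0 | 1 | 1 | 1 | 1 | 2 | 2 |
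| $m_5$ | 0 | 1 | 2 | 1 | 1 | 2 | 1 | 2 | 2 | 2 |

| $d$ | 7 | 9 | 17 | 11 | 13 | 19 |
|---|---|---|---|---|---|---|
| $m_2$ | 0 | 0 | 0 | 1 | 1 | 1 |
| $m_{2'}$ | 1 | 0 | 1 | 0 | 1 | 1 |
| $m_4$ | 0 | 1 | 1 | 1 | 1 | 1 |
| $m_6$ | 1 | 1 | 2 | 1 | 1 | 2 |

In each table, the first three columns kill the three coefficients involving only the last three variables. On the next three columns, the form is then $m_3$ (respectively $m_2$) times a linear form in the last three variables. That linear form vanishes on three independent vectors, so it is zero. This settles odd $d$.

For even $d$, what remains is $m_1$ times a linear form in the other four variables. It vanishes on the independent vectors $(1,0,1,1)$, $(1,1,1,2)$, $(1,1,2,2)$ and $(2,2,2,2)$, so it is zero too. ∎

## 9. Proof of Corollary D

Write $b_xb_y=\sum_zh_{x,y,z}b_z$. By [EW2], each $h_{x,y,z}$ is a nonnegative integer combination of quantum integers.

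Let $\mathbf c$ be the two-sided cell of $\psi$, with distinguished involutions $\mathcal D$ and $a$-value $a(\mathbf c)$. We use Lusztig's ring $J_{\mathbf c}$ [L3, Chapters 18 and 20]. It has basis $(t_z)_{z\in\mathbf c}$ and unit $\sum_{d\in\mathcal D}t_d$. Its structure constants are the coefficients of $v^{a(\mathbf c)}$ in the $h_{x,y,z}$. For each $\varphi$ in the family of $\psi$, there is a character $\varphi^J$ of $J_{\mathbf c}$ with
$$\varphi_v(b_w)=\sum_{d\in\mathcal D,\,z\in\mathbf c}h_{w,d,z}\,\varphi^J(t_z).$$
By Theorem A, including (F2),
$$\Theta_\psi(B_w)=\sum_{d,z}h_{w,d,z}\,n_z,\qquad n_z=\sum_\varphi\langle\varphi,\psi\rangle\,\varphi^J(t_z).$$
For $w\in\mathbf c$, the coefficient of $v^{a(\mathbf c)}$ in this expression is $n_w$, because $\sum t_d$ is the unit. So $n_w$ is a multiplicity in $L(B_w)$, and hence a nonnegative integer. Theorem C now gives the corollary. ∎
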